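\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\GOE}{\mathrm{GOE}}
\newcommand{\BPC}{\mathsf{BPC}}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\T}{\top}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\tW}{\widetilde W}
\newcommand{\bq}{\mathbf q}
\newcommand{\bg}{\mathbf g}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness of Certifying the Sherrington--Kirkpatrick\\ Ground State Energy via Bipartite Planted Clique}
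\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ground state energy of the Sherrington--Kirkpatrick Hamiltonian converges to an explicit constant $2P^*$, and a state of energy $2P^*-o(1)$ can be found efficiently. Certifying a matching upper bound is believed to be hard. The evidence has consisted of lower bounds against restricted algorithms, such as Sum-of-Squares, and of a reduction from a spiked model that closely mirrors the problem itself.

We derive hardness from a planted clique assumption. Under the bipartite planted clique conjecture, no circuit of polynomial size certifies the bound $2P^*+o(1)$. Thus certification is harder than search in this model for \emph{all} efficient algorithms. If sparse PCA needs nearly exponential time at one point well below its spectral threshold, then so does certifying $2P^*+\varepsilon_0$, for a fixed $\varepsilon_0>0$.

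The reduction is a random affine map that takes Gaussian noise exactly to the Gaussian Orthogonal Ensemble. It writes its input into the couplings between the frozen spins of a near-optimal state and the directions in which that state can move almost for free. There, a spike far too weak to be seen in the spectrum raises the ground state energy.
\end{abstract}

\section{Introduction}

There are two standard ways to argue that a problem on random inputs is hard. One is to prove that a powerful family of algorithms, such as the Sum-of-Squares (SoS) hierarchy, fails on it. The other is to give a reduction from a problem whose hardness is widely accepted, such as planted clique. A reduction speaks about every efficient algorithm. However, it must reproduce the input distribution of the target problem, and such reductions are scarce.

This paper gives one for the following problem. For a symmetric $n\times n$ matrix $W$, let
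\[
\OPT(W)=\frac1n\max_{x\in\{\pm1\}^n}x^\T Wx .
\]
\begin{definition}
$\GOE(n)$ is the law of a symmetric $n\times n$ matrix whose entries are independent up to symmetry, with law $N(0,1/n)$ off the diagonal and $N(0,2/n)$ on it.
\end{definition}
For $W\sim\GOE(n)$, the form $x^\T Wx$ is the Sherrington--Kirkpatrick (SK) Hamiltonian and $\OPT(W)$ is its ground state energy. By the Parisi formula \cite{Tal06,AC17}, $\OPT(W)\to2P^*$, where $P^*\approx0.7632$.

The search problem is easy. Message passing reaches $2P^*-\varepsilon$ in time $C(\varepsilon)n^2$ \cite{Mon19,AMS21}, and one may take $C(\varepsilon)=O(1/\varepsilon)$ given the solution of the Parisi equation \cite{HCKO26}. These algorithms rely on a property of the Parisi minimizer that was proved in 2026 \cite{Lop26,Che26,Ope26}.

Certification appears to be different. A \emph{certifier} outputs a number that is at least $\OPT(W)$ for every $W$. It \emph{certifies} a bound if, for $W\sim\GOE(n)$, its output is at most that bound with high probability. The top eigenvalue certifies $2+o(1)$, and nothing better is known in polynomial time. Ghosh, Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR20} proved that SoS of degree $n^\delta$ does no better. Such a theorem is evidence about all algorithms, and the question behind it is the following.

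\begin{center}
\emph{Under a standard hardness assumption, is certifying the SK ground state energy\\ harder than finding a near-optimal state?}
\end{center}

\noindent\textbf{Our Results.}\enspace
We show that it is. In the bipartite planted clique problem $\BPC(m,p,k_1,k_2)$, one must detect a $k_1\times k_2$ biclique planted in a random $m\times p$ bipartite graph (Definition~\ref{def:bpc}). The following assumption is due to Brennan and Bresler \cite{BB20}. We use its non-uniform form.

\begin{conjecture}[Bipartite planted clique]\label{conj:bpc}
If $m$ and $p$ are polynomially related, $k_1=o(\sqrt m)$ and $k_2=o(\sqrt p)$, then no circuits of polynomial size solve $\BPC(m,p,k_1,k_2)$.
\end{conjecture}

\begin{theorem}[Main I]\label{thm:bpc}
Under Conjecture~\ref{conj:bpc}, no certifier of polynomial size certifies $2P^*+o(1)$.

Suppose the conjecture is assumed only for $k_1\le m^{1/2-\Omega(1)}$ and $k_2\le p^{1/2-\Omega(1)}$. Then for no $\delta>0$ does a certifier of polynomial size certify $2P^*+n^{-\delta}$.
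\end{theorem}

By diagonalization, the first statement says that for every exponent $C$ there is an $\varepsilon>0$ such that certifiers of size $n^C$ cannot reach $2P^*+\varepsilon$. So the running time $C(\varepsilon)n^2$ of the search algorithms has no analogue for certification.

The gap must be allowed to depend on the exponent here, because a biclique that is a constant factor below the threshold can be found in polynomial time. Starting from a harder problem gives a fixed gap. Below, $r_0$ is a large absolute constant and $c_0>0$ is a small one.

\begin{theorem}[Main II]\label{thm:spca}
Fix an integer $r\ge r_0$, and let $\xi$ be a uniformly random vector in $\{0,\pm1\}^m$ with $k=\lfloor m/r^2\rfloor$ nonzero entries. A certifier of $2P^*+r^{-2}$ in dimension $n=\lceil2mr^{1/30}\rceil$ yields a test, larger in size by only $m^{O(1)}$, that distinguishes
\[
N(0,\Id)\qquad\text{from}\qquad N\big(0,\Id+2r^{2/5}\,\xi\xi^\T/k\big)
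\]
using $\lfloor m/r\rfloor$ samples.
\end{theorem}

The spectral method solves this sparse PCA problem only when the spike exceeds $r^{1/2}$. Below that value, low-degree calculations predict that nearly exponential time is needed \cite{BKW20}. Theorem~\ref{thm:spca} needs this prediction for just one value of $r$, with a spike of order $r^{2/5}$.

Both theorems follow from an unconditional statement.

\begin{theorem}[Main III]\label{thm:map}
Let $r,k$ be integers with $r_0\le r\le m^{c_0}$ and $\log m\le k\le m/r^2$. Put $p=\lfloor m/r\rfloor$ and $n=\lceil2mr^{1/30}\rceil$. There is a random affine map $\cR$ from $\R^{m\times p}$ to symmetric $n\times n$ matrices, with $\|\cR(D)-\cR(D')\|\le\|D-D'\|/\sqrt n$, that has the following properties. Let $G\in\R^{m\times p}$ have i.i.d.\ standard Gaussian entries and be independent of $\cR$.
\begin{enumerate}
\item $\cR(G)\sim\GOE(n)$.
\item Let $\xi\in\{0,\pm1\}^m$ have $k$ nonzero entries, and let $w\in\R^p$ satisfy $k\|w\|^2\ge mr^{-3/5}$. Then with high probability, uniformly in $\xi$ and $w$,
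\[
\OPT\big(\cR(G+\xi w^\T)\big)\ge2P^*+r^{-5/3}.
\]
\end{enumerate}
\end{theorem}

The spike $\xi w^\T$ separates from the singular values of $G$ only when $k\|w\|^2$ exceeds $\sqrt{mp}\approx mr^{-1/2}$. The theorem works well below this level.

These results have two limits. They rule out certifying the true value, but they do not show that the spectral bound $2$ is optimal. They also use bipartite graphs with unequal sides, and we do not know how to start from ordinary planted clique.

\medskip\noindent\textbf{Our Approach.}\enspace
The usual way to hide a good solution is to plant it. We instead keep a near-optimal solution that the random matrix already has, and plant an opportunity to improve it.

The reduction runs the message passing algorithm for most of its course. At that point some spins are frozen, and the others can still move in many directions at almost no cost. We put the input into the block of couplings between the frozen spins and these soft directions. Gaussian input leaves the matrix exactly GOE. A spike in the input means that one soft direction, unknown to the reduction, exerts a strong field on a few frozen spins. Moving in that direction and flipping those spins gains energy.

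\medskip\noindent\textbf{Summary of Related Work and Our Contributions.}\enspace
SoS lower bounds for this problem were proved at degree $2$ in \cite{MS16}, at degree $4$ in \cite{MRX20,KB21}, and at degree $n^\delta$ in \cite{GJJPR20}.

The closest earlier result is by Bandeira, Kunisky and Wein \cite{BKW20}. They showed that certifying $2-\varepsilon$ is as hard as detecting a \emph{negative} Boolean spike in a Wishart matrix, with parameters tending to the spectral threshold. Their gap is optimal. Their assumption, which is supported by low-degree calculations, says in effect that a Boolean vector can be hidden in the top eigenspace of $W$. It is not known to follow from any planted clique conjecture.

Reductions from planted clique to certification problems are known for the restricted isometry property \cite{KZ14,WBP16}, where the gap is polynomially large. For SK the gap is at most a constant factor, so a reduction cannot afford the usual losses. To our knowledge, Theorem~\ref{thm:bpc} is the first hardness result for SK certification based on a planted clique conjecture.

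Several tools are borrowed. The martingale construction of near-optimal states is from \cite{Mon19,AMS21}, and the use of soft Hessian directions is from \cite{Sub21,JSS25}. Lemma~\ref{lem:query} is Bolthausen's conditioning argument \cite{Bol14} in the exact form of Reeves \cite{Ree25}, which was applied to SK in \cite{HCKO26}. Spreading a sparse vector by block rotations follows \cite{BB20}. What is new is the placement of the input between frozen spins and soft directions, and the proof that this gains energy.

\section{Technical Preliminaries}

\subsection{Problem statements}

\begin{definition}\label{def:bpc}
In $\BPC(m,p,k_1,k_2)$ the input is $A\in\{\pm1\}^{m\times p}$. Under the null hypothesis, $A$ is uniform. Under the alternative, a uniform matrix is overwritten by $+1$ on $S\times T$, where $S\subseteq[m]$ and $T\subseteq[p]$ are uniformly random sets of sizes $k_1$ and $k_2$. A test solves the problem if both error probabilities tend to $0$.
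\end{definition}

Size refers to Boolean circuits that read real inputs to polynomially many bits. Our reductions are affine maps. Their coefficients are random, independent of the input, and polynomially bounded with high probability. By averaging, these coefficients can be fixed and hard-wired. This is our only use of non-uniformity.

Rounding is harmless. The function $\OPT$ is $1$-Lipschitz in operator norm, and the entries of a GOE matrix have densities bounded by $\sqrt n$. So evaluating the map with $n$ extra bits reproduces the bits read by the certifier on null instances, except with exponentially small probability.

\subsection{The Parisi diffusion}

For a nonnegative, nondecreasing, integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
\[
\partial_t\Phi+\tfrac12\big(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|.
\]
The functional $\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt$ attains its minimum, which is $P^*$ \cite{AC17}. Fix the minimizer $\gamma$. Let $B$ be a standard Brownian motion with filtration $(\cF_t)$, and define
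\[
dX_t=\gamma(t)\,\partial_x\Phi(t,X_t)\,dt+dB_t,\quad X_0=0,\qquad
M_t=\partial_x\Phi(t,X_t),\qquad u_t=\partial_x^2\Phi(t,X_t).
\]

\begin{fact}[{\cite[Section 6]{AMS21}}]\label{fact:ams}
The function $\Phi$ is continuous on $[0,1]\times\R$, and is even, convex and $1$-Lipschitz in $x$. For each $T<1$, $\partial_x^2\Phi$ is bounded and Lipschitz on $[0,T]\times\R$. The process $X$ is continuous on $[0,1]$, and $M_t=\int_0^tu_s\,dB_s$. If $\gamma$ is strictly increasing, then $\E M_t^2=t$ for all $t<1$, and $\int_0^1\E u_t\,dt=P^*$.
\end{fact}

\begin{theorem}[{\cite[Theorem 1.3]{Che26}, \cite[Theorem 1.1]{Ope26}}]\label{thm:frsb}
The minimizer $\gamma$ has full support, that is, it is strictly increasing on $[0,1)$.
\end{theorem}

Theorem~\ref{thm:frsb} is the no-overlap-gap assumption of \cite{AMS21}. It is proved in the two recent preprints just cited, and all our results depend on it. It implies that $\E u_t^2=1$ for $t<1$, and that $M_1=\lim_{t\to1}M_t$ takes values in $\{\pm1\}$. For $s,t\le0.995$ the drift of $X$ is bounded, so Fact~\ref{fact:ams} also gives
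\begin{equation}\label{eq:reg}
0\le u_t\le C,\qquad\E(u_t-u_s)^2\le C|t-s|.
\end{equation}

\subsection{Conventions and norm bounds}

The letters $C,c$ denote positive absolute constants. ``W.h.p.'' means with probability tending to $1$ as $m\to\infty$, uniformly in the other parameters. We set
\[
\tau=r^{-1},\qquad h=r^{-2},\qquad L=r^{1/3},\qquad J=\lceil L\log n\rceil+1 .
\]

We write $\approx$ if w.h.p.\ the two sides differ by at most $(r\log n)^{O(1)}n^{-1/4}$. The difference is measured by absolute value for scalars, by $n^{-1/2}$ times the Euclidean norm for vectors in $\R^n$, and by operator norm for matrices. Since $c_0$ is small, such errors are $o(r^{-3})$. When we assert this for a family of $(r\log n)^{O(1)}$ quantities, it holds for all of them at once by a union bound.

We will take $n$ independent copies of one probability space and call them \emph{sites}. If $f$ is a random variable on that space, the bold letter $\mathbf f\in\R^n$ is the vector of its $n$ copies. When $f$ and $f'$ have fourth moments at most $(r\log n)^{O(1)}$, Chebyshev's inequality gives
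\begin{equation}\label{eq:lln}
\tfrac1n\ip{\mathbf f}{\mathbf f'}\approx\E ff'.
\end{equation}

We use the following standard Gaussian estimates \cite{Ver18,Cha05}.
\begin{itemize}
\item A GOE matrix has norm at most $3$ w.h.p.
\item (Sudakov--Fernique.) If two Gaussian processes have the same means, the one with larger increment variances has the larger expected supremum.
\item If $\Psi$ is fixed and $Z\in\R^{n\times p}$ is standard Gaussian, then with probability at least $1-e^{-p/2}$,
\begin{equation}\label{eq:chevet}
\|\Psi Z\|\le\|\Psi\|_F+2\sqrt p\,\|\Psi\|.
\end{equation}
\end{itemize}

\section{Proof Strategy}

This section is informal and is not used in the proofs.

Suppose we add a spike $\theta(\hat s\hat y^\T+\hat y\hat s^\T)$ to $W$. Here $\hat s$ is a unit vector spread over a fraction $\rho$ of the spins, and $\hat y$ is a unit vector supported on the other spins. Suppose also that a near-optimal state can acquire squared overlap $\tau$ with $\hat y$ at an energy cost of $\eta\tau$. Aligning the state with $\hat s$ costs about $K\rho$, where $K$ is the typical local field. The net gain is then of order
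\[
\theta\sqrt{\rho\tau}-K\rho-\eta\tau .
\]
This is positive for a suitable $\rho$ as soon as $\theta^2\gg K\eta$.

The reduction does not know $\hat y$, so it needs a whole subspace of cheap directions. Along the trajectory of the message passing algorithm, the relevant Hessian has a square-root spectral edge at zero. Its softest $n/r$ directions therefore have $\eta\approx r^{-2/3}$. An input of size about $n\times n/r$, on the other hand, can hide a spike with $\theta^2$ close to $r^{-1/2}$. The room between the exponents $1/2$ and $2/3$ pays for all other losses.

Three things must be checked.
\begin{enumerate}
\item The state must be optimal up to an error smaller than the gain. Section~\ref{sec:state} builds such a state, with a large overlap with a vector $\by$.
\item The soft subspace must not depend on the couplings that hold the input. This is why those couplings are attached to frozen spins. Section~\ref{sec:soft} shows that $\by$ is a linear image of a Gaussian seed, that the linear map ignores the frozen spins, and that its image is spread over about $n/r$ dimensions.
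\item The spike must have the right density $\rho$. A biclique is far too sparse, so Section~\ref{sec:reduction} spreads it out with Hadamard matrices.
\end{enumerate}

\section{Building a Near-Optimal State}\label{sec:state}

\subsection{Frozen spins}

The first lemma says that, for a short time, we may treat the spins with large $|X_t|$ as motionless.

\begin{lemma}\label{lem:frozen}
There are times $t_1$ and $t_2=t_1+\tau$ in $[0.98,0.995]$ that are multiples of $\tau$, an event $\Fr\in\cF_{t_1}$, and an $\cF_{t_1}$-measurable variable $\hat u$ such that:
\begin{enumerate}
\item $\Pr[\Fr]\ge2r^{-1/30}$, and $\hat u=0$ on $\Fr$;
\item $\E\hat u^2=1$ and $0\le\hat u\le C_0$, where $C_0\ge1$ is an absolute constant;
\item $\E(u_t-\hat u)^2\le Cr^{-5/6}$ for all $t\in[t_1,t_2]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_0=\sqrt{(\log r)/30}$ and $\Fr=\{|X_{0.98}|\ge x_0\}$. Since $\Phi$ is even and convex, the drift of $X$ points away from $0$. By Tanaka's formula, $|X_t|-B'_t$ is nondecreasing, where $B'_t=\int_0^t\sign(X_s)\,dB_s$ is a Brownian motion. For large $r$ it follows that
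\[
\Pr[\Fr]\ge\Pr[B'_{0.98}\ge x_0]\ge2e^{-x_0^2}=2r^{-1/30}.
\]

On $\Fr$, the process $X$ can hit $0$ during $[0.98,1]$ only if $B'$ drops by $x_0$ from its value at time $0.98$. This has conditional probability at most $e^{-25x_0^2}=r^{-5/6}$. If $X$ does not hit $0$, then $M_1=\sign X_{0.98}$, because the convex functions $\Phi(t,\cdot)$ converge to $|\cdot|$. A conditional mean minimizes squared error, so
\[
\int_{0.98}^1\E[u_t^2\mathbf 1_{\Fr}]\,dt=\E[(M_1-M_{0.98})^2\mathbf 1_{\Fr}]\le\E[(M_1-\sign X_{0.98})^2\mathbf 1_{\Fr}]\le4r^{-5/6}.
\]

Choose $t'\in[0.98,0.99]$ with $\E[u_{t'}^2\mathbf 1_{\Fr}]\le400r^{-5/6}$. Let $t_1=\lceil rt'\rceil/r$, and let $\hat u$ be $u_{t'}\mathbf 1_{\Fr^c}$ rescaled to have second moment $1$. Then $\E(\hat u-u_{t'})^2\le Cr^{-5/6}$, and \eqref{eq:reg} gives the remaining claims.
\end{proof}

We call a site \emph{frozen} if $\Fr$ holds there.

\subsection{Query systems}

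We now describe how to sample a GOE matrix together with a sequence of adaptive matrix--vector products.

\begin{definition}
A \emph{query system} consists of $\sigma$-fields $\cG_0\subseteq\dots\subseteq\cG_R$ and pairs of random variables $(q_a,g_a)$, for $1\le a\le R$, such that:
\begin{itemize}
\item $q_a$ is $\cG_{a-1}$-measurable, and $q_1,\dots,q_R$ are orthonormal in $L^2$;
\item $g_a$ is $\cG_a$-measurable, standard Gaussian, and independent of $\cG_{a-1}$;
\item $R$ and the moments $\E q_a^4$ are at most $(r\log n)^{O(1)}$.
\end{itemize}
\end{definition}
The \emph{$\cG_a$-data} is the information in $\cG_a$ at all $n$ sites.

\begin{lemma}\label{lem:query}
For a query system there are a symmetric matrix $\Gamma$ and an orthogonal projector $\Pi$ of rank $n-R$, determined by the vectors $\bq_a,\bg_a$, such that $\Pi\bq_a=0$ for all $a$ and the following hold.
\begin{enumerate}
\item If $V\sim\GOE(n)$ is independent of the $\cG_R$-data, then $\Gamma+\Pi V\Pi$ has law $\GOE(n)$ and is independent of the $\cG_0$-data.
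\item $\Gamma\approx\frac1n\sum_a(\bq_a\bg_a^\T+\bg_a\bq_a^\T)$ and $\Pi\approx\Id-\frac1n\sum_a\bq_a\bq_a^\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Gram--Schmidt to $\bq_1,\dots,\bq_R$ to get orthonormal vectors $e_1,\dots,e_R$, using a fixed rule at any degenerate step. Let $P_a=\Id-\sum_{a'\le a}e_{a'}e_{a'}^\T$. Set $\Pi=P_R$ and $\Gamma=\sum_a\Gamma^{(a)}$, where
\[
\Gamma^{(a)}=\frac1{\sqrt n}\Big(e_a(P_a\bg_a)^\T+(P_a\bg_a)e_a^\T+\sqrt2\,\ip{e_a}{\bg_a}\,e_ae_a^\T\Big).
\]

Given the $\cG_{a-1}$-data, $e_a$ and $P_a$ are fixed and $\bg_a$ is standard Gaussian. By orthogonal invariance of the GOE, $\Gamma^{(a)}+P_aVP_a$ then has the same law as $P_{a-1}VP_{a-1}$. Downward induction on $a$ shows that, given the $\cG_a$-data, $\sum_{a'>a}\Gamma^{(a')}+\Pi V\Pi$ has the law of $P_aVP_a$. The case $a=0$ is the first claim.

By \eqref{eq:lln}, the Gram matrix of the vectors $\bq_a/\sqrt n$ is $\approx\Id$. So the projection of $\bq_a$ onto the span of the earlier vectors is $\approx0$, and $\sqrt n\,e_a\approx\bq_a$. Also $\E\|(\Id-P_a)\bg_a\|^2=a$, so $P_a\bg_a\approx\bg_a$ and $\ip{e_a}{\bg_a}/\sqrt n\approx0$. The second claim follows.
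\end{proof}

\subsection{The ideal experiment}

On the interval $[t_1,t_2]$ we use a chain of queries that starts from a fresh seed and is weighted by a smooth window. For $0\le j\le J$, let
\[
\omega_j=(e^{-j/L}-e^{-2j/L})/\nu,
\]
where $\nu>0$ is chosen so that $\sum_j\omega_j^2=1$. Then $\omega_0=0$ and $\nu^2\ge cL$. Moreover $\omega_J\le C/n$ and $|\omega_{j+1}-\omega_j|\le3e^{-j/L}/(L\nu)$. Hence $\kappa=\sum_{j<J}\omega_j\omega_{j+1}$ satisfies
\begin{equation}\label{eq:kappa}
2(1-\kappa)=\omega_J^2+\sum_{j<J}(\omega_{j+1}-\omega_j)^2\le CL^{-2}=Cr^{-2/3}.
\end{equation}

Each site carries the Brownian motion $B$ and an independent standard Gaussian vector $z'\in\R^J$. With $\omega=(\omega_1,\dots,\omega_J)$, define
\[
\zeta=\frac{B_{t_2}-B_{t_1}}{\sqrt\tau},\qquad z=\zeta\,\omega+(\Id-\omega\omega^\T)z',\qquad x=M_1,\qquad y=\hat u\,\zeta .
\]
Then $z=(z_1,\dots,z_J)$ is standard Gaussian, is independent of $\cF_{t_1}$, and satisfies $\sum_j\omega_jz_j=\zeta$. The vector $\bx\in\{\pm1\}^n$ is our state, and $\bz_1$ is the seed.

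We use two kinds of pairs. The \emph{ordinary pair} with index $a$ is
\[
\Big(\frac{M_{ah}-M_{(a-1)h}}{\sqrt h},\ \frac{B_{(a+1)h}-B_{ah}}{\sqrt h}\Big).
\]
The \emph{soft pairs} are $(\hat uz_j,\,z_{j+1})$ for $1\le j<J$. They form two query systems.
\begin{itemize}
\item The \emph{first system} consists of the ordinary pairs with $1\le a<t_1/h$, and has $\cG_a=\cF_{(a+1)h}$.
\item The \emph{second system} consists of the soft pairs, followed by the ordinary pairs with $t_2/h<a<1/h$. Its $\sigma$-fields are $\cG_j=\cF_{t_1}\vee\sigma(z_1,\dots,z_{j+1})$ for $0\le j\le J-2$, and $\cG_{J-1+i}=\cF_{t_2+(i+1)h}\vee\sigma(z)$ for $i\ge0$.
\end{itemize}
The queries are orthonormal because $\E\hat u^2=1$, $\E M_t^2=t$, and martingale increments have conditional mean zero. The other conditions are immediate.

Let $(\Gamma_1,\Pi_1)$ and $(\Gamma_2,\Pi_2)$ be the matrices given by Lemma~\ref{lem:query}. The \emph{ideal experiment} samples the $n$ sites and an independent $V\sim\GOE(n)$, and sets
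\[
\tW=\Gamma_2+\Pi_2V\Pi_2,\qquad W=\Gamma_1+\Pi_1\tW\Pi_1 .
\]
By Lemma~\ref{lem:query}, both are GOE matrices. Moreover, the $\cF_{t_1}$-data, the seed $\bz_1$ and the matrix $\tW$ are mutually independent.

\begin{lemma}\label{lem:energy}
In the ideal experiment $\Pi_1\by\approx\by$, and w.h.p.
\[
\tfrac1n\,\bx^\T W\bx\ge2P^*-Cr^{-5/3},\qquad\tfrac1n\ip{\bx}{\by}\ge\tfrac34\sqrt\tau .
\]
\end{lemma}
\begin{proof}
The variables of the first system are $\cF_{t_1}$-measurable. Those of the second system, and $y$, have mean zero given $\cF_{t_1}$. By \eqref{eq:lln} and Lemma~\ref{lem:query}, $\Pi_1\by\approx\by$ and $\Pi_1\Gamma_2\Pi_1\approx\Gamma_2$. Since $V$ is independent of the sites, $\frac1n\bx^\T\Pi_1\Pi_2V\Pi_2\Pi_1\bx\approx0$. Therefore
\[
\tfrac1n\,\bx^\T W\bx\approx2\sum_{(q,g)}\E[xq]\,\E[xg],
\]
where the sum is over the pairs of both systems.

By It\^o's isometry, the ordinary pair with index $a$ contributes $\int_{ah}^{(a+1)h}\E u_t\,dt$ to the sum. These intervals cover $[h,t_1]\cup[t_2+h,1]$.

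For the soft pairs, put
\[
\beta_0=\frac1\tau\int_{t_1}^{t_2}\E u_t\,dt,\qquad\beta_1=\frac1\tau\int_{t_1}^{t_2}\E[\hat uu_t]\,dt .
\]
Both lie in $[0,1]$, and Lemma~\ref{lem:frozen} gives
\[
1-\beta_1=\frac1{2\tau}\int_{t_1}^{t_2}\E(u_t-\hat u)^2\,dt\le Cr^{-5/6}.
\]
The variable $z_j-\omega_j\zeta$ is centered and independent of $B$. Hence $\E[xz_j]=\omega_j\sqrt\tau\,\beta_0$ and $\E[x\hat uz_j]=\omega_j\sqrt\tau\,\beta_1$. The soft pairs thus contribute $\tau\beta_0\beta_1\kappa$ in total.

Since $\int_0^1\E u_t\,dt=P^*$ and $\E u_t\le1$, the whole sum is at least
\[
P^*-2h-\tau\big((1-\beta_1)+(1-\kappa)\big)\ge P^*-Cr^{-5/3},
\]
by \eqref{eq:kappa}. Finally, $\frac1n\ip{\bx}{\by}\approx\E xy=\sqrt\tau\,\beta_1$.
\end{proof}

\section{Proving that the Soft Direction Is Spread Out}\label{sec:soft}

We now show that $\by$ is essentially a linear function of the seed. Let $U$ be the diagonal matrix of the values of $\hat u$ at the sites, and let $b=\E\hat u\le1$. Define
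\[
K_\alpha=e^{\alpha}\Id+e^{-\alpha}bU-U^{1/2}\tW U^{1/2},\qquad
\Psi=\frac1\nu\,U^{1/2}\big(K_{1/L}^{-1}-K_{2/L}^{-1}\big)U^{1/2},
\]
with $\Psi=0$ if an inverse does not exist. Since $U$ vanishes at frozen sites, so do the corresponding rows of $\Psi$. For the same reason, \emph{$\Psi$ does not depend on any entry of $\tW$ that involves a frozen site}.

\subsection{A spectral gap}

\begin{lemma}\label{lem:gap}
For $\alpha\in\{1/L,2/L\}$, w.h.p.\ $K_\alpha\succeq c\alpha^2\Id$.
\end{lemma}
\begin{proof}
Put
\[
\mu=\frac{\alpha}{16C_0},\qquad\Lambda=e^\alpha-\frac{\mu\alpha}8,\qquad d=e^{-\alpha}b+\mu .
\]
Then $\Lambda\ge1+\alpha/2$, so $\Lambda^{-2}\le1-\alpha/2$. Also $b/\Lambda\le e^{-\alpha}b+\mu\alpha/8$. Using $\mu\hat u\le1/2$, $\E\hat u^2=1$ and $\E\hat u^3\le C_0$, we get
\[
\E\frac{\hat u}{\Lambda-\mu\hat u}\le\frac b\Lambda+\frac\mu{\Lambda^2}+2C_0\mu^2\le d-\frac{\mu\alpha}4 .
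\]
Let $\bg\in\R^n$ be an independent standard Gaussian vector. By Chebyshev's inequality, the event
\[
\mathcal E=\Big\{\frac1n\sum_i\frac{U_{ii}\,\bg_i^2}{\Lambda-\mu U_{ii}}\le d\Big\}
\]
fails with probability at most $C/(\alpha^4n)$. Hence w.h.p.\ $\Pr[\mathcal E^c\mid U]\le\alpha^{-4}n^{-1/2}$. Condition on such a $U$.

Let $f=U^{1/2}\phi$, where $\phi$ ranges over unit vectors. We compare the Gaussian processes $f^\T\tW f$ and $2n^{-1/2}\|f\|\ip{\bg}{f}$. The increment variance of the second exceeds that of the first by
\[
\frac2n\Big[(\|f\|^2-\|f'\|^2)^2+2\big(\|f\|\|f'\|-\ip f{f'}\big)^2\Big]\ge0 .
\]
By the Sudakov--Fernique inequality,
\[
\E\,\lambda_{\max}\big(U^{1/2}\tW U^{1/2}-e^{-\alpha}bU\big)\le\E\max_\phi\Big[\frac2{\sqrt n}\|f\|\ip{\bg}{f}-e^{-\alpha}b\|f\|^2\Big].
\]

On $\mathcal E$, Cauchy--Schwarz gives $\ip{\bg}{f}^2\le nd(\Lambda-\mu\|f\|^2)$, and so
\[
\frac2{\sqrt n}\|f\|\ip{\bg}{f}\le2\sqrt{d\|f\|^2(\Lambda-\mu\|f\|^2)}\le d\|f\|^2+\Lambda-\mu\|f\|^2=e^{-\alpha}b\|f\|^2+\Lambda .
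\]
Off $\mathcal E$, the maximum is at most $2C_0\|\bg\|/\sqrt n$. The expected top eigenvalue is therefore at most $\Lambda+C\alpha^{-2}n^{-1/4}$.

As a function of the standard Gaussians defining $\tW$, this eigenvalue is $C/\sqrt n$-Lipschitz. By Gaussian concentration it is w.h.p.\ at most $\Lambda+\mu\alpha/16$. Thus $K_\alpha\succeq(\mu\alpha/16)\Id$.
\end{proof}

\subsection{Linearity in the seed}

\begin{lemma}\label{lem:linear}
In the ideal experiment $\Psi\bz_1\approx\by$. Moreover, w.h.p.\ $\|\Psi\|\le C\sqrt r$ and $\|\Psi\|_F\le2\sqrt n$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:gap} and $\nu^2\ge cL$ give $\|\Psi\|\le CL^{3/2}=C\sqrt r$.

Write $\bq_j=U\bz_j$ for the soft queries, and set $\bq_0=0$. For $1\le j<J$ we have $\Pi_2\bq_j=0$. So Lemma~\ref{lem:query} and \eqref{eq:lln} give
\[
\tW\bq_j\approx\sum_{(q,g)}\big(\bg\,\E[qq_j]+\bq\,\E[gq_j]\big)=\bz_{j+1}+b\,\bq_{j-1},
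\]
where the sum is over the second system.

Let $\phi_\alpha=\sum_{j=1}^{J-1}e^{-\alpha j}U^{1/2}\bz_j$. Multiply the last display by $e^{-\alpha j}U^{1/2}$ and sum over $j$. The boundary terms at $j=J-1$ are negligible because $e^{-\alpha(J-1)}\le1/n$. We obtain
\[
U^{1/2}\tW U^{1/2}\phi_\alpha\approx e^\alpha\phi_\alpha-U^{1/2}\bz_1+e^{-\alpha}bU\phi_\alpha,
\]
that is, $K_\alpha\phi_\alpha\approx U^{1/2}\bz_1$. By Lemma~\ref{lem:gap},
\[
U^{1/2}K_\alpha^{-1}U^{1/2}\bz_1\approx\sum_{j=1}^{J-1}e^{-\alpha j}\bq_j .
\]
Subtracting the identities for the two values of $\alpha$ gives $\Psi\bz_1\approx\sum_{j<J}\omega_jU\bz_j\approx\by$.

Finally, $\bz_1$ is independent of $\Psi$. Given $\Psi$, the variable $\|\Psi\bz_1\|^2$ has mean $\|\Psi\|_F^2$ and variance at most $2n\|\Psi\|^4$. Hence $\frac1n\|\Psi\|_F^2\approx\frac1n\|\by\|^2\approx1$.
\end{proof}

\section{The Reduction}\label{sec:reduction}

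This section proves Theorem~\ref{thm:map}. Let $\ell$ be the largest power of two such that $\rho=k\ell/n$ is at most $r^{-101/60}$. It exists because $k\le m/r^2$. We have
\begin{equation}\label{eq:params}
\tfrac12r^{-101/60}\le\rho\le r^{-101/60},\qquad n/m\le3r^{1/30},\qquad k\ell\le m/8 .
\end{equation}
Let $m'\le2m$ be the least multiple of $\ell$ that is at least $m$. Let $H$ be the block-diagonal orthogonal $m'\times m'$ matrix whose blocks are $\ell\times\ell$ Hadamard matrices with entries $\pm\ell^{-1/2}$.

\subsection{The map}

On input $D\in\R^{m\times p}$, the map $\cR$ does the following.
\begin{enumerate}
\item Sample the $\cF_{t_1}$-data of $n$ sites. This determines $\Gamma_1$, $\Pi_1$, $U$ and the frozen sites. Let $I$ consist of the first $m'$ frozen sites. If there are too few, let $\tW$ be a fresh GOE matrix and go to step 4.
\item Sample the blocks $\tW_{I,I}$ and $\tW_{I^c,I^c}$ as in $\GOE(n)$. These determine $\Psi$. Sample a standard Gaussian $Z\in\R^{n\times p}$, and set $Y=\Psi Z/(C_1\sqrt n)$ for a large absolute constant $C_1$. If $\|Y\|>1$, replace $Y$ by $0$. The rows of $Y$ in $I$ vanish. Let $Y_0$ consist of the other rows.
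\item Append $m'-m$ standard Gaussian rows to $D$. Let $O$ be $H$ times a uniformly random signed permutation matrix, and let $N\in\R^{I\times I^c}$ be standard Gaussian. Set
\[
\tW_{I,I^c}=\frac1{\sqrt n}\Big(ODY_0^\T+N(\Id-Y_0Y_0^\T)^{1/2}\Big),\qquad\tW_{I^c,I}=\tW_{I,I^c}^\T .
\]
\item Output $\Gamma_1+\Pi_1\tW\Pi_1$.
\end{enumerate}
The map is affine in $D$. It satisfies the stated Lipschitz bound because $\|Y\|\le1$. The expected number of frozen sites is at least $2nr^{-1/30}\ge4m$, so w.h.p.\ there are enough of them.

\subsection{Gaussian inputs}

Let $D=G$. Condition on $O$ and on everything sampled in steps 1 and 2. The rows of $\sqrt n\,\tW_{I,I^c}$ are then independent centered Gaussian vectors with covariance $Y_0Y_0^\T+(\Id-Y_0Y_0^\T)=\Id$. Hence $\tW\sim\GOE(n)$, and
\begin{equation}\label{eq:indep}
\text{the $\cF_{t_1}$-data, $\tW$, $Z$ and $O$ are mutually independent.}
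\end{equation}
Lemma~\ref{lem:query} shows that $\cR(G)\sim\GOE(n)$. This is the first part of Theorem~\ref{thm:map}.

\subsection{Spiked inputs}

Keep the notation $\tW$ and $W=\cR(G)$ for the run on $G$. Let $v=w/\|w\|$. Let $s=O\xi$, where $\xi$ is padded with zeros, and view $s$ as a vector in $\R^n$ supported on $I$. With the same random choices,
\begin{equation}\label{eq:spiked}
\cR(G+\xi w^\T)=W+\frac{\|w\|}{\sqrt n}\,\Pi_1\big(s(Yv)^\T+(Yv)s^\T\big)\Pi_1 .
\end{equation}

\paragraph{Coupling with the ideal experiment.}
Set $\bz_1=Zv$. By \eqref{eq:indep}, the triple formed by the $\cF_{t_1}$-data, $\bz_1$ and $\tW$ has the same law as in the ideal experiment. Using fresh randomness, sample the rest of that experiment from its conditional law given this triple. This defines $\bx$ and $\by$, and Lemmas~\ref{lem:energy} and~\ref{lem:linear} apply to them. The matrix $O$ is independent of the entire ideal experiment.

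Also, $Z$ is independent of $\Psi$. By \eqref{eq:chevet}, Lemma~\ref{lem:linear} and $p\le n/r$, w.h.p.
\[
\|\Psi Z\|\le2\sqrt n+C\sqrt{rp}\le C_1\sqrt n,
\]
for a suitable choice of $C_1$. So w.h.p.\ $Y$ is not replaced by $0$, and
\begin{equation}\label{eq:Yv}
C_1\sqrt n\,Yv=\Psi\bz_1\approx\by .
\end{equation}

Define the improved state $\bx'\in\{\pm1\}^n$ by $\bx'_i=\sign s_i$ if $s_i\ne0$, and $\bx'_i=\bx_i$ otherwise. The signed permutation sends the support of $\xi$ to a uniformly random set of $k$ positions in $I$. Call a block of $H$ \emph{occupied} if it contains one of these positions. Then $\bx'$ and $\bx$ differ only on occupied blocks, which contain at most $k\ell=\rho n$ sites.

\begin{lemma}[The cost]\label{lem:cost}
W.h.p.\ $\frac1n\,\bx'^\T W\bx'\ge2P^*-Cr^{-5/3}$.
\end{lemma}
\begin{proof}
Condition on the ideal experiment, and assume $\|W\|\le3$. For a block $Q$, let $\Sigma(Q)=\sum_{i\in Q}|(W\bx)_i|$. Let $Q_1,\dots,Q_k$ be the blocks containing the $k$ random positions. Expanding the quadratic form around $\bx$ gives
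\[
\bx'^\T W\bx'\ge\bx^\T W\bx-4\sum_{j=1}^k\Sigma(Q_j)-12\rho n .
\]

By Cauchy--Schwarz, $\sum_Q\Sigma(Q)^2\le\ell\|W\bx\|^2\le9\ell n$. Each $Q_j$ is uniform among the $m'/\ell$ blocks, so $\E\,\Sigma(Q_j)^2\le9\ell^2n/m$. The positions are sampled without replacement, so the covariances are nonpositive. Hence $\sum_j\Sigma(Q_j)$ has mean at most $3k\ell\sqrt{n/m}$ and variance at most $9k\ell^2n/m$. With probability at least $1-1/k$, it is at most $6\rho n\sqrt{n/m}$.

The loss per spin is therefore at most $36\rho\sqrt{n/m}$, which is at most $Cr^{-5/3}$ by \eqref{eq:params}. Lemma~\ref{lem:energy} completes the proof.
\end{proof}

\begin{lemma}[The gain]\label{lem:gain}
W.h.p.\ $\ip{\bx'}{\Pi_1s}\ge\frac14\sqrt{\rho nk}$ and $\ip{\bx'}{\Pi_1Yv}\ge\sqrt{\tau n}/(2C_1)$.
\end{lemma}
\begin{proof}
Reveal the $k$ positions one at a time. Each falls in an already occupied block with conditional probability at most $k\ell/(m'-k)\le1/4$. So w.h.p.\ at least $k/2$ blocks are occupied.

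Suppose a block contains $j\ge1$ positions. On that block, $s$ has squared Euclidean norm $j$ and entries of size at most $j/\sqrt\ell$. Its $\ell_1$-norm there is thus at least $\sqrt\ell$. It follows that
\[
\ip{\bx'}{s}=\|s\|_1\ge\tfrac12k\sqrt\ell=\tfrac12\sqrt{\rho nk}.
\]

Because the permutation is signed, $\E_O[ss^\T]$ is $k/m'$ times the identity on $I$. The projector $\Id-\Pi_1$ has rank at most $r^2$, so $\E\|(\Id-\Pi_1)s\|^2\le r^2k/m$. By Markov's inequality, w.h.p.
\[
|\ip{\bx'}{(\Id-\Pi_1)s}|\le\sqrt{nk}\,m^{-1/4}\le\tfrac14\sqrt{\rho nk}.
\]
This proves the first bound.

For the second, \eqref{eq:Yv} and Lemma~\ref{lem:energy} give $C_1\sqrt n\,\Pi_1Yv\approx\by$. The vector $\by$ vanishes on $I$, so w.h.p.\ $\ip{\bx'}{\by}=\ip{\bx}{\by}\ge\frac34n\sqrt\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}, second part]
Evaluate \eqref{eq:spiked} at $\bx'$. By Lemma~\ref{lem:gain}, the spike contributes an energy per spin of at least
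\[
\frac{2\|w\|}{n^{3/2}}\cdot\frac{\sqrt{\rho nk}}4\cdot\frac{\sqrt{\tau n}}{2C_1}
=\frac1{4C_1}\sqrt{\frac{k\|w\|^2}{n}\,\rho\,\tau}.
\]
By hypothesis and \eqref{eq:params}, $k\|w\|^2/n\ge\frac13r^{-38/60}$, $\rho\ge\frac12r^{-101/60}$ and $\tau=r^{-60/60}$. So the contribution is at least $cr^{-199/120}$. Adding Lemma~\ref{lem:cost}, w.h.p.
\[
\OPT\big(\cR(G+\xi w^\T)\big)\ge2P^*+cr^{-199/120}-Cr^{-200/120}.
\]
For $r\ge r_0$ this is at least $2P^*+r^{-5/3}$.
\end{proof}

\section{Sherrington--Kirkpatrick Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:bpc}]
Suppose a certifier of polynomial size certifies $2P^*+\varepsilon(n)$, where $\varepsilon(n)\to0$. We may assume that $\varepsilon$ is positive and nonincreasing. Set
\[
r=\big\lfloor\min\{m^{c_0},\varepsilon(m)^{-1/2}\}\big\rfloor,\quad p=\lfloor m/r\rfloor,\quad
k_1=\lceil2r^{-1/20}\sqrt m\rceil,\quad k_2=\lceil2r^{-1/20}\sqrt p\rceil .
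\]
Since $r\to\infty$, we have $k_1=o(\sqrt m)$ and $k_2=o(\sqrt p)$. If $\varepsilon(n)=n^{-\delta}$, then $r=m^{\Omega(1)}$, so $k_1\le m^{1/2-\Omega(1)}$ and $k_2\le p^{1/2-\Omega(1)}$. For both parts of the theorem it therefore suffices to solve $\BPC(m,p,k_1,k_2)$.

Given $A$, let $D_{ij}=A_{ij}|g_{ij}|$, with independent standard Gaussians $g_{ij}$. Take $\cR$ from Theorem~\ref{thm:map} with $k=k_1$, and run the certifier on $\cR(D)$. Report a biclique if its output exceeds $2P^*+r^{-2}$.

Under the null hypothesis, $D$ is standard Gaussian, so $\cR(D)\sim\GOE(n)$. Since $\varepsilon(n)\le r^{-2}$, w.h.p.\ no biclique is reported.

Under the alternative, let $G$ be the matrix that the same procedure would produce from the graph before planting. It is standard Gaussian and independent of $(S,T)$. The difference $D-G$ equals $|G_{ij}|-G_{ij}$ on $S\times T$ and vanishes elsewhere. Thus
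\[
D=G+\sqrt{2/\pi}\,\mathbf 1_S\mathbf 1_T^\T+E,
\]
where $E$ is supported on $S\times T$ and has i.i.d.\ centered subgaussian entries there. W.h.p.\ $\|E\|\le C(\sqrt{k_1}+\sqrt{k_2})\le Cm^{1/4}$ \cite{Ver18}. For $\xi=\mathbf 1_S$ and $w=\sqrt{2/\pi}\,\mathbf 1_T$,
\[
k_1\|w\|^2=\tfrac2\pi k_1k_2\ge\tfrac8\pi r^{-1/10}\sqrt{mp}\ge mr^{-3/5}.
\]
Theorem~\ref{thm:map} and its Lipschitz bound give, w.h.p.,
\[
\OPT(\cR(D))\ge2P^*+r^{-5/3}-Cm^{-1/4}>2P^*+r^{-2}.
\]
The certifier's output is at least $\OPT(\cR(D))$, so the biclique is reported.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spca}]
Let $D$ have the $p=\lfloor m/r\rfloor$ samples as its columns, and apply the same test to $\cR(D)$. Under the null hypothesis, $D$ is standard Gaussian. Under the alternative, $D=G+\xi w^\T$ with $w=\sqrt{2r^{2/5}/k}\;w'$, where $w'\in\R^p$ is an independent standard Gaussian vector. W.h.p.\ $k\|w\|^2=2r^{2/5}\|w'\|^2\ge mr^{-3/5}$, so Theorem~\ref{thm:map} applies.
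\end{proof}

\section{Open Problems}

The main remaining question is whether the whole gap follows from a planted clique assumption.

\begin{conjecture}
Conjecture~\ref{conj:bpc} implies that for no $\varepsilon>0$ does a certifier of polynomial size certify $2-\varepsilon$.
\end{conjecture}

Even a fixed constant gap would need a new idea. Under our map, a biclique with $k_1k_2=o(\sqrt{mp})$ moves the matrix by only $o(1)$ in operator norm.

It would also be good to start from ordinary planted clique. Keeping a $1/r$ fraction of the columns of a square instance leaves a spike with $\theta^2=o(1/r)$. This is below the level $r^{-2/3}$ that our method needs.

Finally, our map uses Gaussian conditioning in an essential way. We do not know the analogous theorem for $\pm1$ couplings, or for MaxCut on random regular graphs.

\end{document}
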